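\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\wW}{\widetilde{W}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Stability of KP-II line solitons in $L^2$]
{A short proof of the stability of KP-II line solitons in $L^2(\R^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mizumachi proved that line solitons of the KP-II equation are orbitally and
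asymptotically stable, up to modulations of amplitude and phase, under small
perturbations which are $x$-derivatives or are polynomially localized.
We give a short proof based on the Miura transformation and on energy
estimates for the viscous Burgers equation. It applies to every small
perturbation in $L^2(\R^2)$ and shows that only the phase has to be modulated.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}
We are concerned with the KP-II equation
\begin{equation}\label{eq:KPII}
\pd_x(\pd_tu+\pd_x^3u+3\pd_x(u^2))+3\pd_y^2u=0\,,\qquad (x,y)\in\R^2\,,
\end{equation}
which Kadomtsev and Petviashvili \cite{KP} introduced in order to decide whether
KdV solitons survive slow variations in a second space variable. For $c>0$, put
$$\varphi_c(x)=c\sech^2\Big(\sqrt{\frac c2}\,x\Big)\,.$$
Viewed as a function on the plane, the KdV soliton $\varphi_c(x-2ct)$ solves
\eqref{eq:KPII} and is called a line soliton. Its $L^2(\R^2)$-perturbations
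exist globally in time by a theorem of Molinet, Saut and Tzvetkov \cite{MST},
which builds on \cite{Bourgain}.

We begin with a review of earlier work. For the KdV equation, orbital stability
was derived from the Hamiltonian in \cite{Benjamin,Bona}, and asymptotic
stability from linear decay in exponentially weighted spaces in \cite{PW}.
Merle and Vega \cite{MV} found another route, which passes through the kink of
the modified KdV equation by means of the Miura transformation. See also
\cite{BK}.

The Hamiltonian of \eqref{eq:KPII} is indefinite, but the Miura transformation
remains available (see \cite{KM}). Mizumachi and Tzvetkov \cite{MT} used it to
treat perturbations that are periodic in $y$. On $\R^2$, stability was proved by
Mizumachi, first for exponentially localized perturbations \cite{Mi1}, and then
for small perturbations in $H^{1/2}\cap\pd_xL^2$ or in $\la x\ra^{-s}H^1$ with
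$s>1$ \cite{Mi2}. The proof in \cite{Mi2} combines the semigroup estimates of
\cite{Mi1}, a system of Burgers equations for the local amplitude $c(t,y)$ and
the local phase $x(t,y)$, a normal form for that system, and the scattering
theory of \cite{HHK}. More recently, Pompili \cite{Po} constructed on $\R^2$ the
B\"acklund transformation which adds a line soliton to a small solution. He
regarded the Miura relation as a forced viscous Burgers equation with time
variable $y$, and obtained $L^2$-stability for perturbations lying on a manifold
of codimension one in a weighted space.

Our aim is to prove the theorems of \cite{Mi2} by energy estimates alone.
The argument yields the following stronger statements.

\begin{theorem}\label{thm:stability}
For every $c_0>0$ there are $\eps_0>0$ and $C>0$ with the following property.
Let $u$ be the solution of \eqref{eq:KPII} with
$u(0,x,y)=\varphi_{c_0}(x)+v_0(x,y)$, where $\|v_0\|_{L^2(\R^2)}<\eps_0$.
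Then there is a $C^1$-function $x(t,y)$ such that for all $t\ge0$, $k\ge0$
and $R>0$,
\begin{gather}
\label{OS}
\|u(t,x,y)-\varphi_{c_0}(x-x(t,y))\|_{L^2(\R^2)}\le C\|v_0\|_{L^2}\,,\\
\label{phase-sup}
\|\pd_yx(t,\cdot)\|_{H^k(\R)}+\|\pd_tx(t,\cdot)-2c_0\|_{H^k(\R)}
\le C\|v_0\|_{L^2}\,,\\
\label{phase2}
\lim_{t\to\infty}\|\pd_yx(t,\cdot)\|_{H^k(\R)}=0\,,\\
\label{AS}
\lim_{t\to\infty}\|u(t,x+x(t,y),y)-\varphi_{c_0}(x)\|_{L^2((x>-R)\times\R_y)}=0\,.
\end{gather}
\end{theorem}

\begin{theorem}\label{thm:large}
For every $c_0>0$ there is a $C>0$ with the following property. Let $u$ be as
above with an arbitrary $v_0\in L^2(\R^2)$. Then for each $t$ there is a
Lipschitz function $\gamma$ such that
$$\|u(t,x,y)-\varphi_{c_0}(x-2c_0t-\gamma(y))\|_{L^2(\R^2)}
+\|\gamma'\|_{L^2(\R)}\le C\|v_0\|_{L^2}\,.$$
\end{theorem}

\begin{remark}
The hypotheses of Theorems~1.1 and 1.2 of \cite{Mi2} both imply that
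$\|v_0\|_{L^2}$ is small. All conclusions of those theorems follow from
Theorem~\ref{thm:stability} with the choice $c(t,y)\equiv c_0$.
\end{remark}

\begin{remark}
Our proof depends on the integrability of \eqref{eq:KPII}. It gives no rate of
decay, and it does not describe the waves that run along the crest. For such
information on localized perturbations, see \cite{Mi1,Mi3}.
\end{remark}

We now describe the proof. Let $c_0=2$, and use a frame in which the soliton is
at rest. At each fixed time we solve
\begin{equation}\label{eq:forward}
q_y-q_{xx}+(q^2)_x+u_x=0
\end{equation}
for a function $q$ close to $\tanh x$, and we put $U=u-2q_x$. Then
\begin{equation}\label{eq:backward}
q_y+q_{xx}+(q^2)_x+U_x=0\,.
\end{equation}
Thus we remove the soliton, whereas \cite{Po} starts from $U$ and adds one.
The two equations are parabolic in opposite directions of $y$. For
\eqref{eq:forward} the profile $\tanh x$ is expansive, and the plain energy
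estimate produces $q$ for every perturbation in $L^2$, together with the bound
$\|U\|_{L^2}\le\|u-\varphi_2\|_{L^2}$. The function $U$ solves KP-II, so its
norm is conserved. For \eqref{eq:backward} the same profile is a viscous shock.
The $L^2$-contraction of shocks up to a shift, due to Kang and Vasseur
\cite{KV}, bounds the distance from $u$ to a bent line soliton by $\|U\|_{L^2}$.
This gives Theorem~\ref{thm:large}.

As in \cite{MT}, the only dynamical input for asymptotic stability is that small
solutions fall behind the soliton. To exploit this on $\R^2$ we remove the
soliton twice, once for each orientation of the $y$-axis. Both resulting small
solutions disappear from the vicinity of the crest. This forces the two
functions $q$ to agree there in the limit. Since they solve Burgers equations
with opposite time directions, they become stationary, and the data ahead of the
crest identify the limit as $\tanh x$.

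The paper is organized as follows. Section~\ref{sec:pre} collects preliminary
facts. In Section~\ref{sec:removal} we construct $U$, and in
Section~\ref{sec:time} we follow it in time. Theorem~\ref{thm:large} is proved
in Section~\ref{sec:L2}. A smooth phase is chosen in Section~\ref{sec:phase},
the decay estimates are proved in Section~\ref{sec:decay}, and
Section~\ref{sec:proof} concludes the proof of Theorem~\ref{thm:stability}.

We close the introduction with some notation. All functions are real. We write
$\|\cdot\|$ for the norm of $L^2(\R^2)$, $|\cdot|_p$ for the norm of $L^p(\R)$,
$\int$ for integrals in one variable and $\iint$ for integrals over $\R^2$.
For a function on $\R^2$, $|f|_p$ is taken in the first variable with $y$ fixed.
We use $\|f\|_{H^k(\R)}^2=\sum_{j\le k}|\pd^jf|_2^2$,
$H^\infty=\bigcap_kH^k(\R^2)$ and $\la x\ra=(1+x^2)^{1/2}$. The symbol
$a\lesssim b$ stands for $a\le Cb$ with a constant $C$.

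\section{Preliminaries}
\label{sec:pre}
By the scaling $u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$, it is
enough to study $\varphi=\varphi_2$. Put $Q=\tanh x$, so that $Q'=1-Q^2$,
$\varphi=2Q'$ and $\varphi''+3\varphi^2-4\varphi=0$. Until
Section~\ref{sec:proof} we write $u(t,x,y)$ for $u(t,x+4t,y)$, and $v=u-\varphi$.

The only result on \eqref{eq:KPII} that we take from the literature is the
following.
\begin{proposition}[{\cite[Theorem~1.2]{MST}}]\label{prop:gwp}
For each $v_0\in L^2(\R^2)$ there is a global solution $u=\varphi+v$ with
$v\in C(\R;L^2)$ and $v(0)=v_0$, unique in a Bourgain space. For each $t$, the
map $v_0\mapsto v(t)$ is continuous on $L^2$. If $v_0\in H^s(\R^2)$ with
$s\ge0$, then $v\in C(\R;H^s)$.
\end{proposition}
We call $u$ \emph{regular} if $v_0\in\pd_xH^\infty$. Such data are dense in
$L^2$. With $\mL_0=-\pd_x^3+4\pd_x-3\pd_x^{-1}\pd_y^2$, the Duhamel formula
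$$v(t)=e^{t\mL_0}v_0-3\pd_x\int_0^te^{(t-s)\mL_0}(2\varphi v+v^2)(s)\,ds$$
shows that a regular solution has $v=V_x$ with $V\in C(\R;H^\infty)$. Hence
$v\in C^1(\R;H^\infty)$, and $W=V_y$ satisfies
\begin{equation}\label{eq:system}
u_t-4u_x+u_{xxx}+6uu_x+3W_y=0\,,\qquad W_x=u_y\,.
\end{equation}

Let $E$ be the space of $r\in C(\R_y;L^2(\R_x))$ for which the first of the norms
$$\|r\|_E^2=\sup_y|r|_2^2+\iint(r_x^2+Q'r^2)\,,\qquad
\|f\|_X^2=\iint f^2\sech x$$
is finite, and let $X$ be the weighted $L^2$-space given by the second. From
$|r|_\infty^2\le|r|_2|r_x|_2$ and
$|r(x,y)-r(x',y)|\le|x-x'|^{1/2}|r_x|_2$ we get
\begin{equation}\label{eq:E}
\int|r|_\infty^4\,dy\le\|r\|_E^4\,,\qquad
\int r(x,y)^2\,dy\lesssim\la x\ra\|r\|_E^2\,.
\end{equation}
In particular $E\subset X$. If $a(x)>0$ and $|a'|\le a$, then
$\sup_xaf^2\le\frac12\int|(af^2)_x|$. With $J=\int a(f^2+f_x^2)\,dx$, this gives
\begin{equation}\label{eq:sob}
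\sup_xaf^2\le J\,,\qquad\int a|f|^3\le|f|_2J\,,\qquad\int af^4\le|f|_2^2J\,.
\end{equation}
Energy identities in $y$ will be applied to functions with
$f\in L^2_{loc}(\R_y;H^1)$ and $f_y\in L^2_{loc}(\R_y;H^{-1})$. Such functions
belong to $C(\R_y;L^2)$, and the identities are justified by mollifying in $y$.

For $R\in\R$ let $\chi_R(x)=(1+e^{R-x})^{-1}$. Then
$$0<\chi_R'\le\chi_R\le e^{x-R}\,,\qquad|\chi_R''|\le\chi_R'\,,\qquad
\chi_R'''\le\chi_R'\,.$$
The next lemma is the monotonicity formula of de Bouard and Martel \cite{dBM}.
We include its proof.
\begin{lemma}\label{lem:virial}
Suppose that $U,\wW\in L^\infty_{loc}(\R;H^\infty)$ satisfy \eqref{eq:system} in
place of $u,W$. Then $\|U(t)\|=\|U(0)\|$. There is an absolute constant
$\delta_0>0$ such that if $\|U(0)\|<\delta_0$, then
\begin{equation}\label{eq:mono}
\iint\chi_R(x+2t)U(t)^2\le\iint\chi_R(x)U(0)^2\qquad(t\ge0,\ R\in\R)\,.
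\end{equation}
\end{lemma}
\begin{proof}
For $a=1$ and for $a=\chi_R(x+2t)$, integration by parts gives
$$\frac d{dt}\iint aU^2=-\iint a_x(2U^2+3U_x^2+3\wW^2-4U^3)+\iint a_{xxx}U^2\,.$$
The first choice proves conservation. For the second, let
$J=\iint a_x(U^2+U_x^2+\wW^2)$. Since
$\frac d{dy}\int a_xU^2\,dx=-2\int\wW(a_xU)_x\,dx$, we have
$\sup_y\int a_xU^2\,dx\lesssim J$. Also $\int\sup_x(a_xU^2)\,dy\le J$ by
\eqref{eq:sob}. Therefore $\iint a_x^2U^4\lesssim J^2$ and
$\iint a_x|U|^3\lesssim\|U\|J$. Thus the derivative is at most
$-(1-C\|U\|)J\le0$.
\end{proof}

\section{Removal of the line soliton}
\label{sec:removal}
In this section time is frozen. With $u=\varphi+v$ and $q=Q+r$, equation
\eqref{eq:forward} reads
\begin{equation}\label{eq:r}
r_y-r_{xx}+(2Qr+r^2+v)_x=0\,.
\end{equation}

\begin{proposition}\label{prop:removal}
For every $v\in L^2(\R^2)$, equation \eqref{eq:r} has a unique solution
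$r\in E$. Put $\mB(v)=v-2r_x=u-2q_x$.
\begin{enumerate}
\item[(i)] We have $\|r\|_E\lesssim\|v\|$, $\lim_{y\to\pm\infty}|r|_2=0$ and
\begin{equation}\label{eq:norm}
\|\mB(v)\|^2=\|v\|^2-4\iint Q'r^2\,.
\end{equation}
\item[(ii)] The map $v\mapsto r$ is Lipschitz from bounded sets of $L^2$ to $X$,
and $\mB:L^2\to L^2$ is continuous.
\item[(iii)] If $v$ ranges over a bounded set of $H^\infty$, then $r$ is bounded
in $L^\infty(\R^2)$, and $r_x$, $r_y$, $Q'r$ are bounded in $H^\infty$.
\end{enumerate}
\end{proposition}

Uniqueness and continuity will follow from a linear estimate.
\begin{claim}\label{cl:linear}
Let $b,g\in E$ and $f\in X$ satisfy $g_y-g_{xx}+(2(Q+b)g+f)_x=0$. Then
$\|g\|_X+\|g_x\|_X\le C\|f\|_X$, where $C$ depends only on an upper bound for
$\|b\|_E$.
\end{claim}
\begin{proof}
Let $\omega=\sech x$, $e_0(y)=\int\omega g^2$ and $e_1(y)=\int\omega g_x^2$.
Multiply the equation by $\omega g$. Since
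$\omega Q'-\omega'Q-\frac12\omega''=(\frac12+Q')\omega$, we find
$$\tfrac12e_0'+e_1+\tfrac12e_0\le\int(2bg+f)(\omega g)_x\,.$$
Now use $|\omega'|\le\omega$, Young's inequality and
$C|b|_\infty^2\le\frac14+C^2|b|_\infty^4$ to obtain
$$e_0'+e_1+\tfrac14e_0\le C_1|b|_\infty^4e_0+C_1\int\omega f^2\,.$$
By \eqref{eq:E}, both $|b|_\infty^4$ and $e_0$ are integrable in $y$. In
particular $\liminf_{y\to-\infty}e_0=0$. We multiply by
$\exp(-C_1\int_{-\infty}^y|b|_\infty^4)$ and integrate over $\R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:removal}]
If $r_1,r_2\in E$ correspond to $v_1,v_2$, then Claim~\ref{cl:linear} applies to
$g=r_1-r_2$, $b=(r_1+r_2)/2$ and $f=v_1-v_2$. This proves uniqueness.

For existence, first let $v\in C_0^\infty(\R^2)$. We solve the semilinear heat
equation \eqref{eq:r} forward in $y$, with $r=0$ for $y$ near $-\infty$. The
estimates below show that the solution is global. Multiplication by $r$ gives
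\begin{equation}\label{eq:energy}
\frac12\frac d{dy}|r|_2^2+|r_x|_2^2+\int Q'r^2=\int vr_x\,,
\end{equation}
whence
\begin{equation}\label{eq:rbound}
\|r\|_E\lesssim\|v\|\,,\qquad|r(\cdot,y)|_2\le\|v\|_{L^2(\R\times(-\infty,y))}\,.
\end{equation}
Next write $r_y-r_{xx}=F:=-2Q'r-2(Q+r)r_x-v_x$, so that
$$\frac d{dy}|\pd_x^{k+1}r|_2^2+|\pd_x^{k+2}r|_2^2\le|\pd_x^kF|_2^2\,.$$
For $k=0$ we use $|rr_x|_2^2\le|r|_2^2|r_x|_2|r_{xx}|_2$ and absorb the last
factor. For $k\ge1$ we use
$\|rr_x\|_{H^k_x}\lesssim\|r\|_{H^k_x}\|r_x\|_{H^k_x}$ and
$|\pd_x^jQ'|\lesssim Q'$. By induction, $r$ is bounded in $L^\infty_yH^k_x$ and
$r_x$ in $L^2_yH^k_x$ for all $k$, in terms of Sobolev norms of $v$. The
equation then bounds the $y$-derivatives, and we obtain (iii).

For general $v$, take $v_n\in C_0^\infty$ converging to $v$ in $L^2$, and in
$H^\infty$ if $v\in H^\infty$. By Claim~\ref{cl:linear}, $r_n$ and $\pd_xr_n$
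converge in $X$. The limit $r$ solves \eqref{eq:r} and inherits
\eqref{eq:rbound} and (iii). Since $r_y\in L^2_{loc}(\R_y;H^{-1})$, it belongs
to $E$ and satisfies \eqref{eq:energy}.

By \eqref{eq:rbound}, $|r|_2\to0$ as $y\to-\infty$. By \eqref{eq:energy},
$|r|_2$ has a limit $\ell$ as $y\to\infty$. To see that $\ell=0$, let $\kappa>0$
and choose a smooth $\rho$ with $\rho(s)=s^2/2$ for $|s|\le\kappa$,
$0\le\rho''\le1$ and $\rho''(s)=0$ for $|s|\ge2\kappa$. Then
$$\frac d{dy}\int\rho(r)=-\int\rho''(r)r_x(r_x-v)
-2\int Q'\Big(\int_0^rs\rho''(s)\,ds\Big)dx\le\frac14|v|_2^2\,.$$
By \eqref{eq:E}, $|r|_\infty\le\kappa$ along a sequence $y_n\to\infty$. Hence,
for any $y_0$,
$$\frac{\ell^2}2\le\int\rho(r(x,y_0))\,dx+\frac14\|v\|_{L^2(y>y_0)}^2\,.$$
Since $\rho(s)\le\min(s^2,2\kappa|s|)$, the integral tends to $0$ as
$\kappa\to0$. Letting $y_0\to\infty$ afterwards, we get $\ell=0$. Integration of
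\eqref{eq:energy} now gives $\iint(r_x^2+Q'r^2)=\iint vr_x$, which is
\eqref{eq:norm}.

The Lipschitz bound in (ii) follows from Claim~\ref{cl:linear} and (i). If
$v_n\to v$ in $L^2$, the same claim gives $\mB(v_n)\to\mB(v)$ in $X$, and
\eqref{eq:norm} gives $\|\mB(v_n)\|\to\|\mB(v)\|$. So the convergence is weak in
$L^2$, and therefore strong.
\end{proof}

\section{Time evolution of the transformed solution}
\label{sec:time}
\begin{proposition}\label{prop:time}
Let $u=\varphi+v$ be as in Proposition~\ref{prop:gwp} and $U(t)=\mB(v(t))$. Then
$\|U(t)\|\le\|v_0\|$ for all $t$. If $\|v_0\|<\delta_0$, then
$\lim_{t\to\infty}\|U(t)\|_{L^2(x>-3t/2)}=0$.
\end{proposition}

We need the compatibility of the Lax pair of \eqref{eq:KPII} (see \cite{ZS}),
written for the logarithmic derivative of an eigenfunction. Put
$\Lambda=\pd_y-\pd_x^2+2q\pd_x$ and
$$G(q,u,W)=4q-4q_{xx}+12qq_x-4q^3-6uq+3u_x+3W\,.$$
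\begin{claim}\label{cl:lax}
Let $q,u,W$ be smooth functions of $(x,y)$ with $\Lambda q=-u_x$ and $W_x=u_y$.
Then
\begin{gather}
\label{eq:lax1}\Lambda G(q,u,W)=-4u_x+u_{xxx}+6uu_x+3W_y\,,\\
\label{eq:lax2}G(-q,u-2q_x,2q_y-W)=-G(q,u,W)\,.
\end{gather}
\end{claim}
\begin{proof}
The rules $\Lambda(fg)=f\Lambda g+g\Lambda f-2f_xg_x$ and
$\Lambda f_x=(\Lambda f)_x-2q_xf_x$ give
\begin{align*}
\Lambda q_{xx}&=-u_{xxx}-6q_xq_{xx}\,,&
\Lambda(qq_x)&=-qu_{xx}-2qq_x^2-q_xu_x-2q_xq_{xx}\,,\\
\Lambda q^3&=-3q^2u_x-6qq_x^2\,,&
\Lambda(uq)&=-uu_x+q(u_y-u_{xx}+2qu_x)-2u_xq_x\,,\\
\Lambda u_x&=u_{xy}-u_{xxx}+2qu_{xx}\,,&
\Lambda W&=W_y-u_{xy}+2qu_y\,.
\end{align*}
Summing with the coefficients of $G$, we obtain \eqref{eq:lax1}. For
\eqref{eq:lax2}, substitute $q_y=q_{xx}-2qq_x-u_x$ on the left.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:time}]
Suppose first that $u$ is regular. Let $q(t)=Q+r(t)$ be given by
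Proposition~\ref{prop:removal}, and let $G=G(q,u,W)$. By \eqref{eq:lax1} and
\eqref{eq:system}, $\Lambda G=-u_t$. Since $G(Q,\varphi,0)=0$,
Proposition~\ref{prop:removal}(iii) shows that $G_x\in H^\infty$, locally
uniformly in $t$.

We claim that $q_t=G_x$. Fix $t$. Subtract the $x$-derivative of
$\Lambda G=-u_t$ from the difference quotient of \eqref{eq:forward}. We find that
$g=\tau^{-1}(q(t+\tau)-q(t))-G_x\in E$ satisfies the equation of
Claim~\ref{cl:linear} with $b=(r(t+\tau)+r(t))/2$ and
$$f=\tau^{-1}(u(t+\tau)-u(t))-u_t+(q(t+\tau)-q(t))G_x\,.$$
As $\tau\to0$, $f\to0$ in $X$ by Proposition~\ref{prop:removal}(ii), so $g\to0$
in $X$. Thus the locally Lipschitz function $t\mapsto r(t)\in X$ has derivative
$G_x$.

Put $\wW=W-2q_y$. Then $U,\wW\in L^\infty_{loc}(\R;H^\infty)$ and $\wW_x=U_y$.
By \eqref{eq:backward}, the triple $(-q,U,-\wW)$ satisfies the hypotheses of
Claim~\ref{cl:lax} with $-y$ in place of $y$. The corresponding operator is
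$-\Lambda-2\pd_x^2$. Hence \eqref{eq:lax1} and \eqref{eq:lax2} give
$$-4U_x+U_{xxx}+6UU_x+3\wW_y=(\Lambda+2\pd_x^2)G=-u_t+2q_{tx}=-U_t\,.$$
So Lemma~\ref{lem:virial} applies, and $\|U(0)\|\le\|v_0\|$ by \eqref{eq:norm}.

By Propositions~\ref{prop:gwp} and \ref{prop:removal}(ii), the identity
$\|U(t)\|=\|U(0)\|$ extends to all $v_0\in L^2$, and \eqref{eq:mono} extends to
all $v_0$ with $\|v_0\|<\delta_0$. Taking $R=t/2$, we get
$\|U(t)\|_{L^2(x>-3t/2)}^2\le2\iint\chi_{t/2}U(0)^2\to0$.
\end{proof}

\section{The $L^2(\R^2)$ estimate and proof of Theorem~\ref{thm:large}}
\label{sec:L2}
\begin{lemma}\label{lem:shock}
Let $v\in L^2(\R^2)$, $u=\varphi+v$, $U=\mB(v)$ and $\kappa>0$. There is a
Lipschitz function $\gamma$ such that
$$\|u-\varphi(x-\gamma(y))\|\le3\|U\|+\kappa\,,\qquad
|\gamma'|_2\le\|U\|+\kappa\,.$$
\end{lemma}

We first rewrite \eqref{eq:backward} around a shifted kink. Given a Lipschitz
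function $\gamma$, let $z=x-\gamma(y)$, regard $U$ as a function of $(z,y)$, and
put
\begin{equation}\label{eq:def}
w=u-\varphi(z)\,,\qquad p=q-Q(z)\,,\qquad h=q_x+q^2-1=p_z+2Qp+p^2\,.
\end{equation}
In these coordinates,
\begin{equation}\label{eq:p}
p_y-\gamma'(Q'+p_z)+(h+U)_z=0\,,\qquad w=U+2p_z\,.
\end{equation}
Multiplying by $\chi(z)p$, where $\chi=1$ or $\chi=\chi_R$, we obtain
\begin{equation}\label{eq:identity}
\begin{split}
\frac12\frac d{dy}\int\chi p^2={}&\int\chi\,(p_z^2-Q'p^2+\gamma'Q'p)
+\int U(\chi p)_z\\
&+\int\Big(\chi'Q-\frac12\chi''-\frac12\gamma'\chi'+\frac23\chi'p\Big)p^2\,.
\end{split}
\end{equation}

The choice of the shift in the next proof, and the use of Poincar\'e's inequality
in the variable $Q(z)$, are taken from \cite{KV}.
\begin{proof}[Proof of Lemma~\ref{lem:shock}]
By Proposition~\ref{prop:removal}(i), there is a $y_0$ with
$|r(\cdot,y_0)|_2+\|v\|_{L^2(y>y_0)}\le\kappa/2$. Let $\gamma=0$ for $y\ge y_0$.
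For $y\le y_0$, let $\gamma$ solve
$$\gamma'=\int Q'(x-\gamma)q(x,y)\,dx\,,\qquad\gamma(y_0)=0\,.$$
The right side is bounded, continuous, and Lipschitz in $\gamma$. Since
$\int Q'Q=0$, the equation says that $\gamma'=\int Q'p\,dz$.

With $s=Q(z)$ we have $\int Q'p^2\,dz=\int_{-1}^1p^2\,ds$ and
$\int p_z^2\,dz=\int_{-1}^1(1-s^2)p_s^2\,ds$. The Legendre operator
$-\pd_s(1-s^2)\pd_s$ has eigenvalues $n(n+1)$, $n\ge0$. Therefore
$$\int Q'p^2\le\frac12|p_z|_2^2+\frac12\Big(\int Q'p\Big)^2\,.$$
For $y<y_0$, \eqref{eq:identity} with $\chi=1$ now gives
$$\frac d{dy}|p|_2^2\ge(\gamma')^2+|p_z|_2^2+2\int Up_z
=(\gamma')^2+|p_z+U|_2^2-|U|_2^2\,.$$
Since $p=r$ at $y=y_0$, integration yields
$$|\gamma'|_2^2+\|p_z+U\|_{L^2(y<y_0)}^2\le\|U\|^2+|r(\cdot,y_0)|_2^2\,.$$
It remains to note that $w=2(p_z+U)-U$ for $y<y_0$ and $w=v$ for $y>y_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
We may assume $v_0\ne0$. Apply Lemma~\ref{lem:shock} to $v(t)$ with
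$\kappa=\|v_0\|$. By Proposition~\ref{prop:time},
\begin{equation}\label{eq:orbital}
\|u(t)-\varphi(x-\gamma(y))\|\le4\|v_0\|\,,\qquad|\gamma'|_2\le2\|v_0\|\,.
\end{equation}
The case of general $c_0$ follows by scaling.
\end{proof}

\section{A priori estimates for the local phase shift}
\label{sec:phase}
We now replace $\gamma$ by a smooth phase. As in \cite{Mi1,Mi2}, it is chosen
band-limited in $y$. Fix $\eta_0>0$, let
$Y=\{f\in L^2(\R)\mid\supp\hat f\subset[-\eta_0,\eta_0]\}$, and let $\Pi$ be the
orthogonal projection onto $Y$. Note that
$|\pd^jf|_2+|\pd^jf|_\infty\le C_j|f|_2$ for $f\in Y$. From now on
$\eps=\|v_0\|$, and constants may depend on $\eta_0$.

\begin{lemma}\label{lem:phase}
If $\eps$ is small enough, there is a $\Gamma\in C^1([0,\infty);Y)$ with
$\Gamma(0)=0$ such that $w(t,z,y)=u(t,z+\Gamma(t,y),y)-\varphi(z)$ satisfies
\begin{gather}
\label{eq:wbound}\|w(t)\|+|\Gamma_y(t)|_2+|\Gamma_t(t)|_2\lesssim\eps\,,\\
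\label{eq:orth}\Pi\int w(t)\varphi'\,dz=e^{-t}\,\Pi\int v_0\varphi'\,dz\,.
\end{gather}
\end{lemma}
\begin{proof}
For $\Gamma\in Y$, define $w$ as above, and put
$\Phi(t,\Gamma)=\Pi\int w\varphi'\,dz\in Y$ and $N=\|w\|+|\Gamma_y|_2$.
For $m\in Y$,
$$\pd_\Gamma\Phi\,m=\Pi\Big[m\Big(|\varphi'|_2^2-\int w\varphi''\,dz\Big)\Big]\,.$$
To compute $\pd_t\Phi$, write $\varphi_\Gamma=\varphi(x-\Gamma(y))$ and
$\bar w=u-\varphi_\Gamma$, and test the KP-II equation against
$\phi=m(y)\varphi_\Gamma\in H^\infty$. Using $\varphi''+3\varphi^2-4\varphi=0$,
we get
$$\int m\,\pd_t\Phi\,dy=\iint\bar w\big\{\phi_{xxxx}
+(6\varphi_\Gamma+3\bar w-4)\phi_{xx}+3\phi_{yy}\big\}
+3\iint\phi\,\pd_y^2\varphi_\Gamma\,.$$
These formulas show that $\Phi:\R\times Y\to Y$ is $C^1$. They also show that if
$N\le\delta$ for a small fixed $\delta$, then
$\|(\pd_\Gamma\Phi)^{-1}\|_{Y\to Y}\lesssim1$ and $|\pd_t\Phi|_2\lesssim N$.

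By the implicit function theorem, the equation
$\Phi(t,\Gamma)=e^{-t}\Phi(0,0)$, which is \eqref{eq:orth}, has a local $C^1$
solution with $\Gamma(0)=0$. As long as $N\le\delta$, it obeys
$|\Gamma_t|_2\lesssim N+\eps$ and can be continued. Now $N(t)$ is continuous and
$N(0)=\eps$. So it suffices to prove that, for $\eps\le\delta$ and $\delta$
small, $N\le\delta$ implies $N\lesssim\eps$.

Take $\gamma$ from \eqref{eq:orbital} and put $f=\Gamma-\gamma$. Then
$\|w-\varphi(z+f)+\varphi(z)\|\le4\eps$. Since
$|\varphi(\cdot+a)-\varphi|_2\gtrsim\min(|a|,1)$ for $a\in\R$, the function
$\min(|f|,1)$ has $H^1$-norm $O(\delta)$. Hence it is everywhere less than $1$,
and $\|f\|_{H^1}\lesssim\delta$. By Taylor's formula,
$$\|w-f\varphi'\|\lesssim\eps+\delta|f|_2\,.$$
Together with \eqref{eq:orth}, this gives $|\Pi f|_2\lesssim\eps+\delta|f|_2$.
On the other hand,
$$|(I-\Pi)f|_2=|(I-\Pi)\gamma|_2\le\eta_0^{-1}|\gamma'|_2\lesssim\eps\,.$$
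Thus $|f|_2\lesssim\eps$ and $\|w\|\lesssim\eps$. Finally,
$\Gamma_y=\Pi\gamma'+(\Pi f)_y$ gives $|\Gamma_y|_2\lesssim\eps$.
\end{proof}

\section{Decay estimates near and ahead of the crest}
\label{sec:decay}
\begin{lemma}\label{lem:decay}
If $\eps$ is small enough, then $|\Gamma_y(t)|_2\to0$ and
$\|w(t)\|_{L^2(z>-K)}\to0$ as $t\to\infty$, for every $K>0$.
\end{lemma}

In this section we use the coordinates $(z,y)$ with $z=x-\Gamma(t,y)$, also in
the definitions of $E$ and $X$. Unless stated otherwise, limits are taken as
$t\to\infty$. Let $p_+,h_+,U_+$ be the functions $p,h,U$ of \eqref{eq:def} for
$u(t)$ and $\gamma=\Gamma(t)$. The reflection $u(t,x,-y)$ is also a solution. We
apply the same construction to it with $\gamma=\Gamma(t,-y)$, reflect back, and
call the resulting functions $p_-,h_-,U_-$. By \eqref{eq:p},
\begin{equation}\label{eq:pm}
\pm\big\{\pd_yp_\pm-\Gamma_y(Q'+\pd_zp_\pm)\big\}+\pd_z(h_\pm+U_\pm)=0\,,
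\qquad w=U_\pm+2\pd_zp_\pm\,.
\end{equation}
By \eqref{eq:wbound}, $|\Gamma_y|_\infty\lesssim\eps$ and
$|\Gamma(t)|_\infty\le t$. Hence Proposition~\ref{prop:time} gives
\begin{equation}\label{eq:U}
\|U_\pm\|\le\eps\,,\qquad\|U_\pm\|_{L^2(z>-K)}\to0\quad\text{for every $K$}\,.
\end{equation}

Since $\Gamma(t)\in H^1(\R)$, we have $p_\pm\in E$ and $|p_\pm|_2\to0$ as
$|y|\to\infty$. Inserting $U=w-2p_z$ into \eqref{eq:identity} with $\chi=1$, we
find for $p=p_+$ that
$$\frac12\frac d{dy}|p|_2^2+|p_z|_2^2+\int Q'p^2=\int wp_z+\Gamma_y\int Q'p\,.$$
The same argument applies to $p_-$ after reflection. From \eqref{eq:wbound},
\eqref{eq:E} and \eqref{eq:sob} we conclude that
\begin{equation}\label{eq:pbound}
\|p_\pm\|_E\lesssim\eps\,,\qquad\iint h_\pm^2\sech\frac z2\lesssim\eps^2\,.
\end{equation}

We first treat the region ahead of the crest.
\begin{claim}\label{cl:right}
For $R\ge0$, with a constant independent of $R$,
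$$\limsup_{t\to\infty}\iint\big\{\chi_R(\pd_zp_\pm)^2+\chi_R'p_\pm^2\big\}
\lesssim e^{-R}\,.$$
\end{claim}
\begin{proof}
By symmetry it is enough to consider $p=p_+$. Let $\chi=\chi_R$, and let $J$ be
the integral in the claim, which is finite by \eqref{eq:E}. Integrating
\eqref{eq:identity} over $y\in\R$ and using $|\chi''|\le\chi'$, we get
\begin{align*}
\frac J2\le{}&\iint\big\{(\chi Q'+\chi'(1-Q))p^2-\Gamma_y\chi Q'p\big\}\\
&+\iint\Big(\frac12\Gamma_y-\frac23p\Big)\chi'p^2-\iint U_+(\chi p)_z\,.
\end{align*}
Since $\chi Q'+\chi'(1-Q)\lesssim e^{-R}e^{-|z|}$, the first integral is
$O(e^{-R})$. The second is $O(\eps J)$ by \eqref{eq:sob} and \eqref{eq:pbound}.
The third is $O(\|\chi^{1/2}U_+\|J^{1/2})$, and $\|\chi^{1/2}U_+\|\to0$ by
\eqref{eq:U}.
\end{proof}

Next we compare $p_+$ with $p_-$.
\begin{claim}\label{cl:h}
We have $\|h_+\|_X\to0$.
\end{claim}
\begin{proof}
Write $o(1)$ for any function that tends to $0$ in $L^2(I\times\R_y)$ for every
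bounded interval $I$. For fixed $R\ge0$, write
$\bar f(y)=\int_R^{R+1}f(z,y)\,dz$. Put
$$d=p_+-p_-\,,\qquad B=h_++h_-+U_++U_-\,.$$
By Claim~\ref{cl:right}, \eqref{eq:U} and \eqref{eq:pbound},
\begin{equation}\label{eq:bar}
\limsup_{t\to\infty}\big(|\bar d|_2+|\bar B|_2\big)\lesssim e^{-R/2}\,.
\end{equation}
By \eqref{eq:pm}, $d_z=(U_--U_+)/2=o(1)$, and so $d=\bar d+o(1)$. Since $R$ is
arbitrary, \eqref{eq:bar} shows that $d=o(1)$. Thus $d\to0$ in
$L^2_yL^\infty_z(I)$, and
$$h_+-h_-=d_z+(2Q+p_++p_-)d=o(1)\,.$$
In other words, $B=2h_++o(1)$.

Adding the two equations in \eqref{eq:pm}, we get $d_y-\Gamma_yd_z+B_z=0$.
Define $D$ by $D_z=d$ and $\bar D=0$. Then
$D_y=\Gamma_y(d-\bar d)-B+\bar B$, and therefore
\begin{equation}\label{eq:hD}
2h_+=\bar B-D_y+o(1)\,.
\end{equation}
Here $D$, $D_z$ and $D_{zz}$ are $o(1)$, and $D_y$ is bounded in
$L^2(I\times\R)$. Hence $\sup_y\|D\|_{L^2(I)}\to0$. As
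$\sup_y|D_z|_2\lesssim\eps$, interpolation gives
$\|D\|_{L^\infty(I\times\R)}\to0$.

Let $0\le\zeta\in C_0^\infty(\R_z)$, $p=p_+$ and
$\Psi=(\zeta D)_z-2(Q+p)\zeta D$. Then $\|\Psi\|+\|\Psi_z\|\to0$. Indeed, this
is clear for the terms without $p$, and for $I\supset\supp\zeta$,
$$\|p\zeta D\|+\|(p\zeta D)_z\|\lesssim
\|p\|_E\big(\|D\|_{L^\infty(I\times\R)}+\|D\|_{L^2_yH^2_z(I)}\big)\,.$$
We have $\pd_yh_+=(\pd_z+2Q+2p)p_y$. Integrating by parts, which is justified by
mollifying $p$ in $y$, and using \eqref{eq:pm}, we find
$$\iint\zeta h_+D_y=\la p_y,\Psi\ra
=\iint\big\{\Gamma_y(Q'+p_z)\Psi+(h_++U_+)\Psi_z\big\}\to0\,.$$
Now multiply \eqref{eq:hD} by $\zeta h_+$ and integrate. By \eqref{eq:pbound}
and \eqref{eq:bar},
$$\limsup_{t\to\infty}\iint\zeta h_+^2\le C_\zeta e^{-R/2}\,,$$
where $C_\zeta$ does not depend on $R$. Letting $R\to\infty$, we obtain
$h_+=o(1)$. The claim follows because \eqref{eq:pbound} controls the region
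where $|z|$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
We drop the subscript $+$. By Claim~\ref{cl:h} and \eqref{eq:U},
$\|h\|_X+\|U\|_X\to0$. Let $m(y)=\int\varphi''p\,dz$. Testing \eqref{eq:pm}
against $\varphi''$, we get
\begin{equation}\label{eq:m}
m_y+\Big(\frac12|\varphi'|_2^2+\int\varphi'''p\,dz\Big)\Gamma_y
=\int\varphi'''(h+U)\,dz\to0\quad\text{in $L^2(\R_y)$}\,.
\end{equation}
By \eqref{eq:pbound}, the coefficient of $\Gamma_y$ is
$\frac12|\varphi'|_2^2+O(\eps)$, uniformly in $y$. Since
$\int w\varphi'\,dz=\int U\varphi'\,dz-2m$, \eqref{eq:orth} gives
$|\Pi m|_2\to0$. Hence $\int m_y\Gamma_y=\int(\Pi m)_y\Gamma_y\to0$.
Multiplying \eqref{eq:m} by $\Gamma_y$, we conclude that $|\Gamma_y|_2\to0$.
Then $|m_y|_2\to0$ by \eqref{eq:m}, and
$$|m|_2\le|\Pi m|_2+\eta_0^{-1}|m_y|_2\to0\,.$$

Next we solve the ordinary differential equation $p_z+2Qp=h-p^2$:
$$p=\alpha(y)Q'+p_1\,,\qquad
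p_1(z,y)=\int_0^z\frac{Q'(z)}{Q'(z_1)}(h-p^2)(z_1,y)\,dz_1\,.$$
The kernel is at most $4e^{-2|z-z_1|}$, so $\|p_1\|_X\lesssim\|h-p^2\|_X$ by
Young's inequality. Since $\int\varphi''Q'\ne0$, we have
$|\alpha|_2\lesssim|m|_2+\|p_1\|_X$. The equation then bounds $p_z$, and
$$\|p\|_X+\|p_z\|_X\lesssim|m|_2+\|h\|_X+\|p^2\|_X\,.$$
By \eqref{eq:sob} and \eqref{eq:pbound},
$\|p^2\|_X\lesssim\eps(\|p\|_X+\|p_z\|_X)$, and this term can be absorbed. Thus
$\|p_z\|_X\to0$.

Finally, we use this on $-K<z<R$ and Claim~\ref{cl:right} on $z>R$. Since
$w=U+2p_z$, it follows from \eqref{eq:U} that
$\limsup_{t\to\infty}\|w\|_{L^2(z>-K)}\lesssim e^{-R/2}$ for every $R\ge0$.
Letting $R\to\infty$ proves the lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm:stability}}
\label{sec:proof}
Write $c_0=2\lambda^2$ and rescale to the soliton $\varphi$. Choose
$\eta_0=1/c_0$, and let $\eps_0$ be so small that Lemmas~\ref{lem:phase} and
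\ref{lem:decay} apply to the rescaled solution. In the original variables, put
$$x(t,y)=2c_0t+\lambda^{-1}\Gamma(\lambda^3t,\lambda^2y)\,.$$
This is a $C^1$-function, because $\Gamma\in C^1([0,\infty);Y)$. The Fourier
transforms in $y$ of $\pd_yx$ and $\pd_tx-2c_0$ are supported in
$[-\frac12,\frac12]$. So the $H^k$-norms of these functions are at most twice
their $L^2$-norms, for every $k$. Hence \eqref{OS} and \eqref{phase-sup} follow
from \eqref{eq:wbound}, and \eqref{phase2} and \eqref{AS} follow from
Lemma~\ref{lem:decay}. \qed

\end{document}
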